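\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,mathrsfs}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}

\title{Particle production in the near-critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the scaling limit of the Ising model on $a\Z^2$ with external field $ha^{15/8}$, at the temperature above the critical one where the zero-field correlation length equals $1$. This quantum field theory is integrable at $h=0$, and is predicted to approach Zamolodchikov's integrable $E_8$ theory as $h\to\infty$. We prove that for all $h$ outside a discrete set it is not integrable: a collision of two particles can produce three, and the particle carries no conserved charge of higher spin. The field need not be small. The main step shows that the production amplitude depends analytically on $h$ along the whole real line. We also identify its derivative at $h=0$.
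\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Camia, Jiang and Newman \cite{CJN20a,CJN20b} showed that the planar Ising model at its critical temperature, in a small field $H$, has mass of order $H^{8/15}$. The scaling limit constructed in \cite{CGN16} is therefore a massive quantum field theory. Much of the interest in it comes from Zamolodchikov's prediction \cite{Zam89} that it is integrable: it has conserved charges of higher spin, and its eight particles scatter elastically. If the temperature varies along with the field, one gets a one-parameter family of scaling limits, known as Ising field theory \cite{MW78,FZ03}. The zero-field members are also integrable. The accepted picture is that integrability is lost in between, where collisions should create particles. This picture rests on formal perturbation theory \cite{DMS96,ZZ11} and on simulations \cite{Jha24}. We know of no earlier rigorous result on scattering in a non-zero field.

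Here we prove that particles are created throughout the high-temperature half of the family, apart from a discrete set of parameters (Theorem \ref{thm:prod}). This covers strongly coupled theories, with parameters arbitrarily close to the $E_8$ point. It follows that the higher conservation laws of both integrable ends fail (Corollary \ref{cor:charge}).

The result comes from Theorem \ref{thm:an}, which says that the $2\to3$ amplitude is analytic in the field. In weakly coupled $P(\varphi)_2$ and $\varphi^4_3$ models, perturbation theory is known to be asymptotic to the scattering matrix \cite{EEF76,OS76,EE79}, but this gives no information at larger coupling. Aks's theorem \cite{Aks65}, that scattering implies production, is false in two dimensions. We instead transport Lee--Yang analyticity from Euclidean momenta to the complex mass shell. The route is provided by the local analyticity method of Bros, Epstein and Glaser \cite{BEG72}, which we combine with boost invariance. A first-order computation at zero field then decides the question at generic field.

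To define the amplitude we need a particle that can be followed analytically as the field varies (Theorem \ref{thm:mass}). At the critical temperature, Jiang and Klausen \cite{JK26} recently proved that the mass spectrum of the covariance is discrete below twice the lowest mass. We use the same two-replica percolation as they do. We replace their state counting by a contraction argument, which is uniform in the field and rules out a crossing of the lowest mass. Related Ornstein--Zernike results are in \cite{Ott20a} (fixed lattice) and \cite{DM25} (zero field).

\subsection{Main results}
Let $1/a$ be a large integer and define $\beta_a<\beta_c$ by $-\log\tanh\beta_a-2\beta_a=a$. Consider the Ising model on $a\Z^2$ at inverse temperature $\beta_a$ with field $a^{15/8}h$, $h\in\R$, and set
\[\Phi^{a,h}:=a^{15/8}\sum_{x\in a\Z^2}\sigma_x\delta_x .\]
By Proposition \ref{prop:limit} below, $\Phi^{a,h}$ converges as $a\downarrow0$ to a Euclidean field $\Phi^h$. Let $\varphi$ be the centered Wightman field reconstructed from it. Its mass spectral measure $\rho_h$ is defined by
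\begin{equation}\label{eq:KL}
K_h(t):=\int_\R\Cov\big(\Phi^h(0,0),\Phi^h(x,t)\big)\,dx=\int e^{-\mu t}\rho_h(d\mu),\qquad t>0.
\end{equation}
Up to a constant, $|h|^{-8/15}$ is the usual scaling variable $(T-T_c)/|H|^{8/15}$. Thus $h=\infty$ corresponds to the critical isotherm.

\begin{theorem}\label{thm:mass}
There are real analytic functions $m,Z:\R\to(0,\infty)$ with the following property. For every $\bar h<\infty$ there is $\kappa>0$ such that, for $|h|\le\bar h$, the restriction of $\rho_h$ to $[0,m(h)+\kappa)$ is $Z(h)\delta_{m(h)}$.
\end{theorem}

Haag--Ruelle theory now gives incoming and outgoing states of particles of mass $m(h)$ with distinct rapidities. Put $\nu(\theta):=(\cosh\theta,\sinh\theta)$. Let $\mathcal X$ be the three-dimensional manifold of $5$-tuples of distinct rapidities with $\nu(\theta_1)+\nu(\theta_2)=\nu(\theta_3)+\nu(\theta_4)+\nu(\theta_5)$. The \emph{production amplitude} is the distribution $A_h$ on $\mathcal X$ given by
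\begin{equation}\label{eq:amp}
\langle\theta_3,\theta_4,\theta_5;\mathrm{out}\,|\,\theta_1,\theta_2;\mathrm{in}\rangle
=\delta^{(2)}\Big(\sum_{j\ge3}\nu(\theta_j)-\sum_{j\le2}\nu(\theta_j)\Big)A_h(\theta_1,\dots,\theta_5).
\end{equation}
For $E\ge4$, let $\Theta(E)\in\mathcal X$ be the symmetric configuration with total energy $Em(h)$:
\[\Theta(E):=(\theta,-\theta,\vartheta,0,-\vartheta),\qquad 2\cosh\theta=1+2\cosh\vartheta=E,\quad\theta>\vartheta>0.\]
The following is the main result of the paper.

\begin{theorem}\label{thm:prod}
There is a set $\mathcal E\subset\R$, with finitely many points in each bounded interval, such that for all $h\notin\mathcal E$ and all $E\ge4$,
\[\Theta(E)\in\operatorname{supp}A_h.\]
In particular, for such $h$ the process $2\to3$ has non-zero probability in every window of center-of-mass energies above $4m(h)$.
\end{theorem}

By a \emph{conserved charge of spin $s\in\R$} we mean a symmetric operator that acts as multiplication by $\sum_je^{s\theta_j}$ on both the incoming and the outgoing states of our particle. We do not ask it to be local. The spins $\pm1$ give energy and momentum. All odd spins occur at $h=0$, and the spins $7,11,13,\dots$ are predicted at the $E_8$ point.

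\begin{corollary}\label{cor:charge}
If $h\notin\mathcal E$, there is no conserved charge of spin $s\ne\pm1$.
\end{corollary}

The last theorem concerns the dependence of $A_h$ on $h$. A \emph{wedge} at a real point $p$ is, in real analytic coordinates, a set $\{k+iy:|k-p|<r,\ |y|<r,\ y\in\Gamma\}$, where $\Gamma$ is an open convex cone. Define
\begin{equation}\label{eq:FF}
\mathcal F(\theta_1,\dots,\theta_5):=\tanh\frac{\theta_1-\theta_2}2\prod_{3\le i<j\le5}\tanh\frac{\theta_i-\theta_j}2\prod_{i\le2<j}\coth\frac{\theta_i-\theta_j}2 .
\end{equation}

\begin{theorem}\label{thm:an}
Let $E\ge4$ and $h_0\in\R$. There are an open interval $J\ni h_0$ and a wedge $W$ at $\Theta(E)$, in the complexification of $\mathcal X$, such that the following hold.
\begin{enumerate}
\item[(a)] For $h\in J$, $A_h$ is near $\Theta(E)$ the boundary value of a holomorphic function $A_h(\zeta)$ on $W$. For each $\zeta\in W$, the map $h\mapsto A_h(\zeta)$ is real analytic on $J$.
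\item[(b)] If $h_0=0$, then $A_h(\zeta)=c_0h\,\mathcal F(\zeta)+O(h^3)$ for each $\zeta\in W$, where $c_0\ne0$ is a constant.
\end{enumerate}
\end{theorem}

\begin{remark}
The leading term in (b) is the one used by Zamolodchikov and Ziyatdinov \cite{ZZ11}. The proof of (a) uses only the conclusions of Proposition \ref{prop:limit} and Theorem \ref{thm:mass}. In any family of planar fields with those properties, the amplitude therefore vanishes near $\Theta(E)$ either for all couplings or for a discrete set of them.
\end{remark}

\begin{remark}
One expects $\mathcal E=\{0\}$, but we do not prove this. Nor do we treat $T<T_c$. To reach it by this method one would need, in particular, analyticity in the temperature across the critical isotherm.
\end{remark}

The corollary takes only a few lines, so we derive it now.
\begin{proof}[Proof of Corollary \ref{cor:charge}]
Apply the charge to each of the two states in \eqref{eq:amp}. This shows that $\sum_{j\le2}e^{s\theta_j}=\sum_{j\ge3}e^{s\theta_j}$ on the support of $A_h$. Hence $2\cosh s\theta-2\cosh s\vartheta=1$ for all $E\ge4$. As $E\to\infty$, the left side is $|s|E^{|s|-1}(1+o(1))+o(1)$, so $|s|=1$.
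\end{proof}

\section{Preliminary definitions and results}
\subsection{Ising model, FK percolation and two replicas}
We work on $a\Z^2$ or on the cylinder $(a\Z/\ell\Z)\times a\Z$, with $\ell$ a large integer. Planar sets are identified with the vertices they contain, and $\Lambda_r:=[-r,r]^2$. We write $P^\eta_\Lambda$ and $E^\eta_\Lambda$ for the Ising measure and expectation in $\Lambda$, at $\beta_a$, with field $a^{15/8}h$ and boundary condition $\eta$. The zero-field FK measures at $\beta_a$ with free and wired boundary conditions are $\mathbb P^f_\Lambda$ and $\mathbb P^w_\Lambda$. Positive constants $c,C$ never depend on $a$ or $\ell$. The FKG, GKS and GHS inequalities are used freely.

\begin{lemma}[\cite{DCM22,DCHN11}]\label{lem:FK}
We have $\mathbb P^w_{\Lambda_{2r}}(\Lambda_1\lr\partial\Lambda_r)\le Ce^{-cr}$ for $r\ge2$, and $\mathbb P^w_{\Lambda_r}(0\lr\partial\Lambda_r)\le C(a/r)^{1/8}$ for $r\ge a$.
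\end{lemma}
The first bound is exponential decay beyond the characteristic length, which is comparable to the correlation length (Theorem 1.3 and Section 2 of \cite{DCM22}). The second follows from the critical one-arm estimate, since $\beta_a<\beta_c$.

\begin{lemma}[\cite{DSS23}]\label{lem:DSS}
Consider a ferromagnetic Ising model on a finite graph, with arbitrary fields in $[-\infty,\infty]$. For a set $A$ of vertices and a vertex $u$, the difference between the means of $\sigma_u$ with $+$ and with $-$ imposed on $A$ is at most its value when all fields vanish.
\end{lemma}

Let $\sigma\sim P^\eta_\Lambda$ and $\sigma'\sim P^{\eta'}_\Lambda$ be independent. Independently, with probability $1-e^{-4\beta_a}$, put a bond on each edge $uv$ with $\sigma_u=\sigma_v=-\sigma'_u=-\sigma'_v$. Call the joint law $\Q=\Q^{\eta,\eta'}_\Lambda$. The bonds divide $\{\sigma\ne\sigma'\}$ into clusters, each of type $(+,-)$ or $(-,+)$. Vertices and bonds of type $(+,-)$ are called \emph{open}. Under $\Q$, the symbol $\lr$ refers to open paths.

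\begin{lemma}[\cite{CMR98,AHP20}]\label{lem:rep}
The open vertices and bonds satisfy the FKG inequality. They are stochastically increasing in $\eta$ and decreasing in $\eta'$. Changing the type of a cluster, including any boundary vertices in it, preserves the unnormalized weight of a configuration.
\end{lemma}

We need two consequences of the last statement. If $\eta=\eta'$, then
\begin{equation}\label{eq:cov}
\Cov(\sigma_u,\sigma_v)=4\,\Q(u\lr v).
\end{equation}
If $\eta\ge\eta'$, let $\cC$ be the set of vertices connected to $\{\eta\ne\eta'\}$, and let $\sigma^\cC$ be $\sigma$ with the spins in $\cC$ reversed. Changing the type of every other cluster shows that
\begin{equation}\label{eq:coupling}
(\sigma,\sigma^\cC)\text{ is a monotone coupling of }P^\eta_\Lambda\text{ and }P^{\eta'}_\Lambda .
\end{equation}
In particular, Lemmas \ref{lem:FK}--\ref{lem:rep} give, for all $\eta,\eta'$,
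\begin{equation}\label{eq:arm}
\Q^{\eta,\eta'}_{\Lambda_r}(0\lr\Lambda_r^c)\le b(r):=\tfrac12\big(E^+_{\Lambda_r}\sigma_0-E^-_{\Lambda_r}\sigma_0\big)\le C(a/r)^{1/8}.
\end{equation}

\subsection{Basic properties}
The next lemma holds in any domain and for any real field. The identity in its proof is the surface tension formula of \cite{AHP20}, and (b) is derived as in \cite{JK26}.

\begin{lemma}\label{lem:mix}
Let $A,B$ be sets of vertices at distance $r\ge1$, with $r\le\ell$ on the cylinder. Suppose $A$ is covered by $k$ unit squares.
\begin{enumerate}
\item[(a)] If $\eta=\eta'$ outside $A\cup B$, then $\Q^{\eta,\eta'}_\Lambda(A\lr B)\le Cke^{-cr}$.
\item[(b)] If $Cke^{-cr}\le1$, the laws of $\sigma|_A$ given any two values of $\sigma|_B$ have density ratio at most $1+Cke^{-cr}$. The same holds with $A$ and $B$ interchanged.
\item[(c)] In the plane, and on the cylinder for $|u-v|\le\ell$,
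\[\Cov(\sigma_u,\sigma_v)\le Ca^{1/4}(a+|u-v|)^{-1/4}e^{-c|u-v|}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat finite domains. Let $Z^{st}$ be the partition function with configuration $s$ on $A$ and $t$ on $B$.

For (a), monotonicity lets us assume that all of $A\cup B$ is open. Changing the type of the clusters that meet $B$ gives
\[1-\Q(A\lr B)=\frac{Z^{+-}Z^{-+}}{Z^{++}Z^{--}}=:e^{-4j}.\]
Hence $\Q(A\lr B)\le4\tanh j$. Contract $B$ to one spin. Choose the field on that spin so that its mean is $\pm\tanh j$ when $A$ carries $\pm$. By Lemma \ref{lem:DSS}, $\tanh j$ is at most the zero-field FK probability that $A$ is connected to $B$, each being wired. Such a connection visits one of at most $Ckr^2$ unit squares at distance about $r/2$ from $A$. Lemma \ref{lem:FK}, applied in a box of radius $r/10$ around that square, proves (a).

For general $s,s',t,t'$, perform the same change of type on the event that no cluster of either type meets both sets. This gives $(1-Cke^{-cr})Z^{st}Z^{s't'}\le Z^{st'}Z^{s't}$, which implies (b).

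For (c), use \eqref{eq:cov}. Condition on the outside of two boxes of radius $\min(1,|u-v|/4)$ around $u$ and $v$, and apply \eqref{eq:arm} and (a).
\end{proof}

\subsection{Time-ordered functions and scattering}
On Minkowski space, $k\cdot x=k^0x^0-k^1x^1$ and $V_+$ is the open forward cone. We write $x\le y$ if $y-x\in\overline V_+$. The letter $I$ denotes a non-empty proper subset of $\{1,\dots,n\}$, and $k_I:=\sum_{j\in I}k_j$. Configurations $x=(x_1,\dots,x_n)$ are taken modulo translations. Fourier transforms have kernel $e^{i\sum k_j\cdot x_j}$ and live on $\{\sum k_j=0\}$. Define the closed cones
\[\mathcal K_I:=\{x:\ x_i\le x_j\text{ for some }i\in I,\ j\notin I\}.\]
The next lemma is the Eckmann--Epstein reconstruction theorem, together with the standard properties of the momentum space function.

\begin{lemma}[\cite{EE79}; see also \cite{BEG72,EGS76}]\label{lem:EE}
Let a centered random distribution be Euclidean invariant and reflection positive. Suppose it clusters exponentially at rate $m_0>0$, and that its $n$-th moments are bounded by $(Cn)^{Cn}\prod_j|f_j|$ for a fixed Schwartz norm. Then its Wightman field $\varphi$ has tempered, Poincar\'e covariant time-ordered products $T$, and the following hold.
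\begin{enumerate}
\item[(a)] Let $\tau_n:=\langle T(\{1,\dots,n\})\rangle$ and $\tau_{n,I}:=\langle T(I)T(I^c)\rangle$. Then $\tau_n-\tau_{n,I}$ is supported in $\mathcal K_I$.
\item[(b)] There is a function $H_n$, holomorphic near every $k$ such that each $k_I$ either has timelike imaginary part or is real with $k_I^2<m_0^2$. At Euclidean points ($k_j^0$ imaginary, $k_j^1$ real), it is the Fourier transform of the $n$-th cumulant, up to a fixed power of $i$.
\item[(c)] Let $q\in\R^n$ have sum zero, with every $q_I\ne0$. Let $p$ be real, with $p_I^0\ge0$ whenever $q_I>0$. Near $p$, the Fourier transform of the truncated part of $\tau_n$ is the boundary value of $H_n$ from the tube
\[\mathscr T_q:=\{k:\ \operatorname{Im}k_I\in V_+\text{ whenever }q_I>0\}.\]
\end{enumerate}
The temperedness bounds on $\tau_n$ and $\tau_{n,I}$, and the bounds on $H_n$ on compact subsets of the tubes, depend only on $n$ and on the assumed moment bound.
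\end{lemma}

\begin{lemma}[Reduction formula \cite{Hep65}]\label{lem:LSZ}
Suppose also that the mass spectral measure of $\varphi$ has an isolated atom of weight $Z$ at $m$. For distinct rapidities, restrict $\prod_{j\le5}(k_j^2-m^2)\,\hat\tau_n$ to
\begin{equation}\label{eq:shell}
(k_1,\dots,k_5)=m\big(-\nu(\theta_1),-\nu(\theta_2),\nu(\theta_3),\nu(\theta_4),\nu(\theta_5)\big).
\end{equation}
Up to a non-zero constant and fixed powers of $m$ and $Z$, the result is the amplitude in \eqref{eq:amp} if $n=5$, and is $\langle\theta_3,\theta_4,\theta_5;\mathrm{out}|\varphi(0)|\theta_1,\theta_2;\mathrm{in}\rangle$ if $n=6$.
\end{lemma}
This is usually stated for a shell that is isolated in the whole spectrum. For distinct velocities, the proof uses isolation only to ensure that $\varphi(f)$ creates a one-particle state from the vacuum when $\hat f$ is supported near the shell. Our hypothesis gives exactly that.

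Finally, we recall the exact solution at zero field.

\begin{lemma}[\cite{SMJ,BKW79,PT81,SO82}]\label{lem:free}
At $h=0$, the correlations $a^{-n/8}\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle$ converge almost everywhere to Euclidean invariant functions. Their Wightman field acts on the Fock space of a free fermion of mass $1$ and reverses the parity of the fermion number. Its scattering states are, up to signs, the Fock states. For distinct rapidities in a fixed order, $\langle\theta_3,\theta_4,\theta_5;\mathrm{out}|\varphi(0)|\theta_1,\theta_2;\mathrm{in}\rangle$ is a non-zero constant times $\mathcal F$.
\end{lemma}

\section{The continuum field and its dependence on $h$}
Put $|f|:=\sum_B\sup_B|f|$, the sum being over the unit squares of the integer grid. We write $\Phi(f):=a^{15/8}\sum_xf(x)\sigma_x$. In a finite $\Lambda\subset a\Z^2$, let $\langle\cdot\rangle_{\Lambda,g}$ be the expectation with free boundary conditions and with field $a^{15/8}g(x)$, which may be complex.

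\begin{proposition}\label{prop:LY}
For each $h_0\in\R$ there are $r,C>0$, independent of $a$ and $\Lambda$, such that the cumulants are holomorphic in $g$ for $\|g-h_0\|_\infty<r$, and satisfy there
\begin{equation}\label{eq:cum}
\big|\langle\Phi(f_1);\dots;\Phi(f_n)\rangle_{\Lambda,g}\big|\le(Cn)^n|f_1|\prod_{j\ge2}\|f_j\|_\infty .
\end{equation}
\end{proposition}
\begin{proof}
Cauchy's estimates for $g+\sum_{j\ge2}z_jf_j$ reduce the claim to $n=1$, at the price of halving $r$. By symmetry we may assume $h_0\ge0$.

Suppose $h_0>0$. When $\operatorname{Re}g>0$, the Lee--Yang theorem \cite{LY52} shows that the partition function is non-zero and that $\operatorname{Re}\langle\sigma_x\rangle_{\Lambda,g}>0$. Apply the Schwarz lemma on the complex line through $h_0$ and $g$. For $\|g-h_0\|_\infty\le h_0/2$ it gives $|\langle\sigma_x\rangle_{\Lambda,g}|\le3\langle\sigma_x\rangle_{\Lambda,h_0}$. By GHS and Lemma \ref{lem:mix}(c), the right side is at most $Ch_0a^{1/8}$.

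The case $h_0=0$ is treated in the Appendix.
\end{proof}

Fix a smooth radial function $0\le\chi\le1$ with compact support, equal to $1$ on the unit disc. Set $\chi_L:=\chi(\cdot/L)$.

\begin{proposition}\label{prop:limit}
For $h\in\R$, $\Phi^{a,h}$ converges in law, with all moments, to a field $\Phi^h$ whose covariance function is strictly positive. After centering, $\Phi^h$ satisfies the hypotheses of Lemma \ref{lem:EE}, uniformly for bounded $h$. Its cumulants extend holomorphically to $|h-h_0|<r$, with the bound \eqref{eq:cum}. Moreover,
\begin{equation}\label{eq:der}
\partial_h\langle\Phi^h(f_1);\dots;\Phi^h(f_n)\rangle\big|_{h=0}=\lim_{L\to\infty}\langle\Phi^0(f_1);\dots;\Phi^0(f_n);\Phi^0(\chi_L)\rangle .
\end{equation}
\end{proposition}
\begin{proof}
At $h=0$, Newman's Gaussian inequality \cite{New75} bounds each correlation by a sum over pairings of two-point functions. With Lemmas \ref{lem:mix}(c) and \ref{lem:free}, this gives convergence of all moments and exponential moments. Hence the model with field $h\chi_L$ converges, to the law of $\Phi^0$ tilted by $e^{h\Phi^0(\chi_L)}$. That law is rotation invariant.

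By Lemma \ref{lem:mix}(b), on a fixed bounded set the lattice laws with fields $h\chi_L$ and $h$ have density ratio $1+O(e^{-cL})$, uniformly in $a$. So the limits $a\downarrow0$ and $L\to\infty$ exist and commute, and $\Phi^h$ is rotation invariant. Translation invariance, reflection positivity and exponential clustering come from the lattice. Holomorphy, \eqref{eq:cum} and \eqref{eq:der} follow from Proposition \ref{prop:LY} and Vitali's theorem. The moment bound follows from \eqref{eq:cum}.

On bounded sets the law of $\Phi^h$ is equivalent to that of $\Phi^0$, so its covariance is non-zero. The covariance is an integrable function by Lemma \ref{lem:mix}(c). The K\"all\'en--Lehmann representation then makes it positive everywhere.
\end{proof}

\section{An isolated mass that is analytic in the field}\label{sec:mass}
This section proves Theorem \ref{thm:mass}. Until its last step we take $0\le h\le\bar h$, $a$ small and $\ell$ large. Constants may depend on $\bar h$, but not on $h$.

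The \emph{collar} of a rectangle $Q$ with integer corners is the part of $Q$ within distance $1/4$ of $\partial Q$. A \emph{circuit of $Q$} is an open circuit in the collar that surrounds the rest of $Q$. A \emph{block} is a segment $B_{z,n}:=[z,z+1)\times\{n\}$ with $z,n$ integers. The first lemma is an analogue of Lemma 2.7 and Proposition 2.8 of \cite{JK26}.

\begin{lemma}\label{lem:RSW}
\begin{enumerate}
\item[(a)] There are $c_Q,n_Q>0$, depending on the size of $Q$, such that $Q$ has a circuit with $\Q$-probability at least $c_Q$ whenever it is at distance at least $n_Q$ from the boundary.
\item[(b)] Let $Q=[z-2,z+2]\times[n-1,n+1]$ be that far from the boundary, and let $A$ be disjoint from $Q$. Then $\Q(A\lr u)\ge ca^{1/8}\,\Q(A\lr B_{z,n})$ for every $u\in B_{z,n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start in the plane. By Proposition \ref{prop:limit} at $\bar h$ and GHS, there are $u,v$ with $|u-v|\ge100$ and $\Cov(\sigma_u,\sigma_v)\ge ca^{1/4}$. Let $q$ be the probability that a $\frac1{50}\times\frac3{50}$ rectangle has an open crossing in the short direction. A path from $u$ to $v$ leaves $u+\Lambda_{10}$ and $v+\Lambda_{10}$. It also crosses one of boundedly many such rectangles in $u+(\Lambda_{20}\setminus\Lambda_{11})$. Thus $ca^{1/4}\le Cq\,b(10)^2$, and \eqref{eq:arm} yields
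\[q\ge c,\qquad b(10)\ge ca^{1/8}.\]
For any symmetric, positively associated bond percolation on $\Z^2$, a lower bound on short crossings implies a lower bound on long crossings, uniformly in the scale (Theorem 1 of \cite{KST23}). Gluing these by FKG proves (a) in the plane. Lemma \ref{lem:mix}(b) extends it to other domains.

For (b), let $\gamma$ be the outermost circuit of $Q$. By FKG, $\Q(\gamma\text{ exists},\,A\lr\gamma)\ge c\,\Q(A\lr B_{z,n})$. The event on the left is determined by the configuration on and outside $\gamma$. Given that configuration, the inside has boundary condition $(+,-)$. So $u\lr\gamma$ with probability at least $b(10)$.
\end{proof}

Let $P^\eta$ be the Ising measure on the upper half-cylinder with configuration $\eta$ at height $0$. For a function $G$ of one row, let $MG(\eta)$ be the $P^\eta$-mean of $G$ evaluated at height $1$. Then $M^nG(\eta)$ is its mean at height $n$. The operator $M$ preserves increasing functions. It is self-adjoint with respect to the law of a row in the full cylinder.

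Let $\mathcal B$ be the space of real functions of a row that are invariant under unit shifts, taken modulo constants. Write $G\succeq G'$ if $G-G'$ is increasing. Let $\|G\|_1$ be the largest change of $G$ when one block is modified. Let $\osc_yG$ be the largest absolute double difference of $G$ when blocks $0$ and $y$ are modified. For a small $\epsilon>0$ chosen below, put
\[\|G\|_2:=\|G\|_1+\max_{y\ne0}e^{\epsilon|y|}\osc_yG,\]
where $|y|$ is the distance to $0$ in $\Z/\ell\Z$. The space $\mathcal B$ is finite-dimensional. By the Perron--Frobenius theorem for cones, the spectral radius $\lambda$ of $M$ on $\mathcal B$ has an eigenvector $F\succeq0$, which we normalize by $\|F\|_1=1$.

By \eqref{eq:coupling} and Lemma \ref{lem:mix}(a), in any domain,
\begin{equation}\label{eq:lip}
\text{changing fixed spins in one unit square changes the mean of $G$ by at most }C\|G\|_1.
\end{equation}
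Revealing a row block by block therefore gives $\operatorname{Var}G\le C\ell\|G\|_1^2$.

Let $\xi:=a^{7/8}\sum_x\sigma_x$, summed over a row, and let $K(n):=\ell^{-1}\Cov(\xi,M^n\xi)$. Lemma \ref{lem:mix}(c) gives $K(0)\le C$. A circuit of $[0,2]\times[-1,11]$ joins $B_{0,0}$ to $B_{0,10}$. So \eqref{eq:cov} and Lemma \ref{lem:RSW}, with (b) used at both ends, give $K(10)\ge c$. Consequently
\begin{equation}\label{eq:lam}
K(n)\le C\lambda^n,\qquad\lambda\ge\lambda_0
\end{equation}
for a constant $\lambda_0\in(0,1/2)$.

Let $\xi_z$ be the part of $\xi$ in block $z$. By \eqref{eq:coupling}, \eqref{eq:arm} and Lemma \ref{lem:mix}(a), modifying block $y$ changes $M\xi_z$ by at most $Ce^{-c|y-z|}$. Summing over $z$ gives $\|M\xi\|_2\le C$ if $\epsilon$ is small.

For $\eta\ge\eta'$ that differ only in block $0$, define
\[p_{z,n}:=\Q^{\eta,\eta'}(\cC\cap B_{z,n}\ne\emptyset),\qquad s_n:=\max_{\eta,\eta'}\sum_zp_{z,n}.\]
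By \eqref{eq:coupling},
\begin{equation}\label{eq:upper}
|M^nG(\eta)-M^nG(\eta')|\le\|G\|_1\sum_zp_{z,n}.
\end{equation}
Taking $G=F$ shows that $\lambda^n\le s_n$. We need an approximate converse.

\begin{lemma}\label{lem:sn}
For $n\ge C$, and $\ell$ large depending on $n$,
\[s_n\le Cn^2K(n-\lceil\sqrt n\,\rceil)+\lambda_0^{2n}\le\lambda^ne^{C\sqrt n}.\]
\end{lemma}
\begin{proof}
Put $k=\lceil\sqrt n\,\rceil$ and $L=C'n$. If $C'$ is large, Lemma \ref{lem:mix}(a) shows that the event $\cC\not\subset\Lambda_L$ contributes at most $\lambda_0^{2n}$ to $\sum_zp_{z,n}$. Off that event, $\cC$ meets at most $CL$ blocks at height $n$. If it meets one, there is an open vertical crossing of $[-L,L]\times[k,n]$.

By Lemma \ref{lem:mix}(b), this crossing is at most four times as likely as in the full cylinder. There, sum over its first and last blocks, and use Lemma \ref{lem:RSW}(b) at both ends together with \eqref{eq:cov}. This bounds its probability by $CLK(n-k)$. The second inequality follows from \eqref{eq:lam}.
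\end{proof}

The next two lemmas are a Lasota--Yorke inequality and a Doeblin condition. Combining such estimates to get a spectral gap is a familiar method; see \cite{Liv95}.

\begin{lemma}\label{lem:LaY}
There are constants $\epsilon>0$, $N$ and $C$ such that for all $G\in\mathcal B$,
\[\|M^NG\|_2\le\tfrac12\lambda^N\|G\|_2+C\|G\|_1.\]
\end{lemma}
\begin{proof}
Let $d=|y|$. For bounded $d$, \eqref{eq:lip} gives $e^{\epsilon d}\osc_yM^NG\le C\|G\|_1$. So we may assume that $d$ is large, depending on $N$. Consider four configurations $\eta^{ij}$, where $i\in\{0,1\}$ indexes the value in block $0$ and $j\in\{0,1\}$ the value in block $y$. At the cost of a factor $4$, we may assume that both changes are monotone.

Let $S$ be the part of the boundary of $\Lambda_{d/2}$ in the upper half-cylinder. Let $f^{ij}(\omega)$ be the $P^{\eta^{ij}}$-mean of $G$ at height $N$, given $\sigma|_S=\omega$. By \eqref{eq:lip}, all these numbers lie within $Cd\|G\|_1$ of one another. By Lemma \ref{lem:mix}(b), the four laws of $\omega$ are within $Ce^{-cd}$ in total variation. Hence the double difference of $M^NG$ is at most
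\begin{equation}\label{eq:dd}
\max_\omega|f^{11}-f^{10}-f^{01}+f^{00}|(\omega)+Cde^{-cd}\|G\|_1.
\end{equation}

Given $\omega$, the two sides of $S$ are independent. The law inside depends only on $i$, and the law outside only on $j$. Use \eqref{eq:coupling} independently on the two sides. Let $p'_z$ and $p''_z$ be the probabilities that the inner and the outer cluster meet $B_{z,N}$. Telescoping over blocks bounds the first term of \eqref{eq:dd} by
\[2\|G\|_2\sum_{z,z'}p'_zp''_{z'}e^{-\epsilon|z-z'|}\le2\|G\|_2\,e^{-\epsilon d}\sum_zp'_ze^{\epsilon|z|}\sum_{z'}p''_{z'}e^{\epsilon|z'-y|}.\]
Lemma \ref{lem:mix}(a) gives $c_1>0$ with $p'_z\le Ce^{-c_1|z|}$ and $p''_{z'}\le Ce^{-c_1(N+|z'-y|)}$.

The inner cluster stays in $\Lambda_{d/4}$ except with probability $Ce^{-cd}$. By Lemma \ref{lem:mix}(b), conditioning on $\omega$ changes the law in that box by at most $Ce^{-cd}$. Lemma \ref{lem:sn} therefore gives $p'_z\le2\lambda^Ne^{C\sqrt N}$ for large $d$.

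Choose $t\in(0,1)$ so small that $\lambda_0^{-t}\le e^{c_1/2}$, and then $\epsilon\le tc_1/2$. Combine the two bounds on $p'_z$, with exponents $t$ and $1-t$. The first term of \eqref{eq:dd} is then at most
\[C\lambda^Ne^{C\sqrt N-c_1N/2}e^{-\epsilon d}\|G\|_2.\]
For small $\epsilon$ the second term is at most $Ce^{-\epsilon d}\|G\|_1$. Taking $N$ large finishes the proof.
\end{proof}

\begin{lemma}\label{lem:Doe}
For each $D<\infty$ there are $c_D,n_D>0$ with the following property. If $G\succeq0$ and $\|G\|_2\le D\|MG\|_1$, then
\[M^nG\succeq c_D\|MG\|_1\,M^nG'\qquad\text{whenever }n\ge n_D\text{ and }\|G'\|_1\le1.\]
\end{lemma}
\begin{proof}
Let $Q_z:=[z-R,z+R]\times[n-1,n+1]$, with $R$ a large integer. Let $\gamma$ be a possible circuit of $Q_z$. Define $g$ by evaluating $G$ at height $n$, with the spins that are not strictly inside $\gamma$ frozen at arbitrary values. We claim that, for $R$ large depending on $D$,
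\begin{equation}\label{eq:inside}
E^+_\gamma g-E^-_\gamma g\ge\tfrac12\|MG\|_1,
\end{equation}
where $E^\pm_\gamma$ refers to the inside of $\gamma$.

Since $MG$ is increasing, $\|MG\|_1=MG(\eta_+)-MG(\eta_-)$ for some $\eta_+\ge\eta_-$ that differ only in block $z$. Place these configurations at height $n-1$. By monotonicity in the boundary condition, the left side of \eqref{eq:inside} is at least $E^{\eta_+}g-E^{\eta_-}g$. Compute this difference, and the same one for $G$, using \eqref{eq:coupling} and reversing one block at a time. Block $y$ is affected with probability at most $Ce^{-c|y-z|}$. The corresponding increments of $g$ and $G$ differ by at most $C\|G\|_2e^{-\epsilon(R-|y-z|)}$. Hence
\[E^{\eta_+}g-E^{\eta_-}g\ge\|MG\|_1-Ce^{-\epsilon R}\|G\|_2,\]
which proves \eqref{eq:inside}.

Now let $\eta\ge\eta'$ differ only in block $0$. Divide the indices $z$ into at most $5R$ classes, so that the rectangles within a class are disjoint. Fix a class. Let $\mathcal A_z$ be the event that $Q_z$ has a circuit and that the outermost one, $\gamma_z$, lies in $\cC$. By FKG and Lemma \ref{lem:RSW}(a), $\Q(\mathcal A_z)\ge c_Rp_{z,n}$ for $n$ large.

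Condition on everything on and outside the circuits $\gamma_z$ of the class. This determines the events $\mathcal A_z$, because a path through the inside of a circuit can be rerouted along it. The insides are conditionally independent. On $\mathcal A_z$, the pair $(\sigma,\sigma^\cC)$ inside $\gamma_z$ couples $P^+_{\gamma_z}$ and $P^-_{\gamma_z}$.

Pass from $\sigma$ to $\sigma^\cC$ by treating these insides one at a time, and then the rest of $\cC$. The last step cannot increase $G$. So \eqref{eq:inside} gives
\[M^nG(\eta)-M^nG(\eta')\ge\tfrac12c_R\|MG\|_1\sum_{z\text{ in the class}}p_{z,n}.\]
Average over the classes and compare with \eqref{eq:upper} for $G'$. Monotone changes of one block generate the order, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
\emph{Contraction.} Put $G_k:=\lambda^{-k}M^k\xi$. Lemma \ref{lem:LaY} gives $\|F\|_2\le C$. Lemma \ref{lem:Doe}, with $G=F$ and $G'$ a multiple of $\pm M\xi$, gives a constant $k_0$ with $-CF\preceq G_{k_0}\preceq CF$. We take $k_0-1$ divisible by $N$, so that also $\|G_{k_0}\|_2\le C$.

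For $k\ge k_0$, let $[\alpha_k,\alpha_k+d_k]$ be the smallest interval with $\alpha_kF\preceq G_k\preceq(\alpha_k+d_k)F$. These intervals are nested. Put $u_k:=\|G_k-\alpha_kF\|_2$. We have $\|G_j-\alpha_kF\|_1\le d_k$ for $j\ge k$. Iterating Lemma \ref{lem:LaY} therefore gives a constant $C_1$ such that
\[u_{k+n}\le\tfrac12u_k+C_1d_k\quad\text{for every positive multiple $n$ of $N$.}\]
Set $v_k:=\max\{d_k,u_k/(4C_1)\}$, so that $u_{k+n}/(4C_1)\le\frac34v_k$.

If $d_k\le v_k/2$, then $d_{k+n}\le v_k/2$. Otherwise consider the increasing functions $G_k-\alpha_kF$ and $(\alpha_k+d_k)F-G_k$. Both have $\|\cdot\|_2\le Cd_k$. Their sum is $d_kF$, so one of them, say $G$, has $\|MG\|_1\ge\lambda_0d_k/2$. For a fixed large multiple $n$ of $N$, Lemma \ref{lem:Doe} with $G'=F$ gives $\lambda^{-n}M^nG\succeq cd_kF$. Hence $d_{k+n}\le(1-c)d_k$.

In both cases $v_{k+n}\le(1-c)v_k$. So there are a number $\alpha$ and a constant $\kappa>0$ with $\|G_k-\alpha F\|_1\le Ce^{-\kappa k}$. Cauchy--Schwarz and the variance bound after \eqref{eq:lip} now give, for some $Z$,
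\begin{equation}\label{eq:pure}
|\lambda^{-n}K(n)-Z|\le Ce^{-\kappa n},\qquad n\ge0.
\end{equation}
Here $Z\le C$ by \eqref{eq:lam}. Lemma \ref{lem:sn} and $\lambda^n\le s_n$ give $Z+Ce^{-\kappa n/2}\ge e^{-C\sqrt n}$. Fixing a large $n$ yields $Z\ge c$.

\emph{The continuum limit.} Let $\ell\to\infty$ and then $a\downarrow0$, along subsequences on which $\lambda$ and $Z$ converge. By Lemma \ref{lem:mix} and Proposition \ref{prop:limit}, the lattice row covariances converge weakly to $K_h$. They are monotone in the distance, by reflection positivity, so they converge pointwise. Thus \eqref{eq:pure} holds for $K_h$. By \eqref{eq:KL}, $\rho_h$ has an atom of weight $Z$ at $m=-\log\lambda$ and no other mass below $m+\kappa$. Exponential clustering gives $m>0$. Negative $h$ follows by spin reversal.

\emph{Analyticity.} Fix $h_0$. Let
\[Y_n(h):=\int e^{-\mu n}\Big(\frac{1-e^{-\mu}}\mu\Big)^2\rho_h(d\mu).\]
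This is the covariance of the field in $[0,1]\times[-1,0]$ with the field in $\R\times[n,n+1]$. By Proposition \ref{prop:limit} and Montel's theorem, the $Y_n$ are holomorphic and uniformly bounded in a disc around $h_0$.

For real $h$, the ratios $r_n:=Y_{n+1}/Y_n$ converge locally uniformly to $\lambda(h)$, so $\lambda$ is continuous. Put $\lambda_*:=\lambda(h_0)$ and $D_n:=Y_nY_{n+2}-Y_{n+1}^2$. On a real interval around $h_0$ we have $|D_n|\le C\lambda_*^{2n}e^{-3\kappa n/4}$. The two-constants theorem gives $|D_n|\le C\lambda_*^{2n}e^{-\kappa n/2}$ in a complex neighborhood of $h_0$.

Fix a large $n_1$. Shrink the neighborhood so that $|Y_{n_1}|\ge c\lambda_*^{n_1}$ and $r_{n_1}$ is close to $\lambda_*$ on it. As long as $|r_j|\ge\lambda_*e^{-\kappa/8}$ for $n_1\le j\le n$, we have
\[|r_{n+1}-r_n|=|D_n|/|Y_nY_{n+1}|\le Ce^{-\kappa n/4},\]
with $C$ independent of $n_1$. By induction this holds for all $n\ge n_1$. Hence $\lambda=\lim r_n$ and $\lim\lambda^{-n}Y_n$ are holomorphic near $h_0$. So are $m$ and $Z$.
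\end{proof}

\section{Proofs of Theorems \ref{thm:prod} and \ref{thm:an}}
We begin with two lemmas of complex analysis. Fix $E\ge4$ and $h_0$. Let $p$ be the point \eqref{eq:shell} with rapidities $\Theta(E)$ and mass $m(h_0)$. Let $\dot p$ be its derivative in $\vartheta$ along the curve $\Theta$. Let $e:=((p_j^0,0))_{j\le5}$. When $n=6$, we append a zero sixth component to $p$, $\dot p$ and $e$. Call $I$ \emph{allowed} if
\[I\setminus\{6\}\in\big\{\{3,4\},\{3,5\},\{4,5\},\{3,4,5\}\big\}.\]

\begin{lemma}\label{lem:wedge}
Let $n\in\{5,6\}$, and let $u$ be a distribution on a neighborhood $U$ of $p$ that is annihilated by the generator of boosts. Suppose that for each $I$ that is not allowed, $u=\hat v_I$ on $U$ for some tempered distribution $v_I$ supported in $\mathcal K_I$. Then $u$ is the boundary value of a holomorphic function on a wedge at $p$, whose cone contains $e$ and $\dot p$.

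If $U$ is fixed and the $v_I$ range over a bounded set, one wedge serves for all $u$. The functions are then uniformly bounded by $C|\operatorname{Im}k|^{-C}$.
\end{lemma}
\begin{proof}
We use three facts on the analytic wave front set $WF_A$ from \cite{Hor90}.
\begin{enumerate}
\item[(i)] The Fourier transform of a tempered distribution supported in a closed cone has all its $WF_A$ directions in that cone (Lemma 8.4.17).
\item[(ii)] If an analytic vector field annihilates $u$, then $WF_A(u)$ is orthogonal to it (Theorem 8.6.1).
\item[(iii)] If the $WF_A$ directions lie in the dual of an open convex cone, then $u$ is locally the boundary value of a holomorphic function with polynomial growth, from any strictly smaller cone (Theorem 8.4.15).
\end{enumerate}
Let $\mathsf B(k^0,k^1):=(k^1,k^0)$ act on each component. By (i) and (ii), $WF_A(u)$ lies in the closed conic set of pairs $(k,x)$ such that $(\mathsf Bk)\cdot x=0$ and $x\in\mathcal K_I$ for every $I$ that is not allowed. Take such a pair with $k=p$ and $x\ne0$. We show that
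\begin{equation}\label{eq:pos}
e\cdot x>0,\qquad\dot p\cdot x>0.
\end{equation}

Let $U_i:=\{j:x_i\le x_j\}$. If $I$ is one of these sets, or an intersection of them, then $x\notin\mathcal K_I$. So each such set is empty, full or allowed. Thus $U_1$ and $U_2$ are full, and we may take $x_1=x_2=0\le x_j$ for all $j$.

None of $U_3,U_4,U_5$ or their intersections meets $\{3,4,5\}$ in exactly one point. Hence there is a labeling $\{i,j,l\}=\{3,4,5\}$ with $x_l\le x_i=x_j$. If $n=6$, then $U_6$ contains $i$ or $j$, so $0\le x_6\le x_i$. The vectors $v:=x_l$ and $v':=x_i-x_l$ therefore lie in $\overline V_+$ and are not both zero. For any $y$ (with $y_6=0$ if $n=6$),
\[y\cdot x=y_{\{3,4,5\}}\cdot v+y_{\{i,j\}}\cdot v'.\]
This is positive if both partial sums of $y$ lie in $V_+$, as they do for $y=e$.

For $\dot p$ we use boost invariance. It lets us replace $\dot p$ by $y=\dot p+s\mathsf Bp$, with any real $s$. In the components $k^\pm=k^0\pm k^1$, and in units of $m(h_0)$,
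\[y^\pm_{\{3,4,5\}}=2\sinh\vartheta\pm s(1+2\cosh\vartheta).\]
Both are positive for $|s|\le1/2$, because $\cosh\vartheta\ge3/2$. It remains to choose $s$ for each pair:
\begin{align*}
s&=0:& y^\pm_{\{3,5\}}&=2\sinh\vartheta,\\
s&=-\tfrac12:& y^\pm_{\{3,4\}}&=\pm\tfrac12(e^{\pm\vartheta}-1),\\
s&=\tfrac12:& y^\pm_{\{4,5\}}&=\pm\tfrac12(1-e^{\mp\vartheta}).
\end{align*}
All of these are positive, which proves \eqref{eq:pos}. By compactness, positivity persists for $k$ near $p$ and for all directions near the segment $[e,\dot p]$. Now (iii) gives the first claim, with a cone $\Gamma$ that does not depend on $u$.

For uniformity, a bounded set of tempered distributions is bounded in the dual of a single Schwartz norm. The families $(v_I)$ in that dual which satisfy the hypotheses form a Banach space. Let $\mathcal S_j$ be the set of families whose function is holomorphic on the wedge of radius $1/j$ with cone $\Gamma$, and is bounded there by $j|\operatorname{Im}k|^{-j}$. These sets are convex and symmetric, and they cover the space. They are closed by Montel's theorem. By Baire's theorem, one of them contains a ball around $0$.
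\end{proof}

The second lemma is a form of the Bernstein--Siciak theorem on separate analyticity \cite{Sic69}.

\begin{lemma}\label{lem:cross}
Let $\Omega\subset\mathbb C^d$ be open and connected, let $\Omega_0\subset\Omega$ be a ball of $\R^d$, and let $J$ be a compact interval. Let $f_h$, $h\in J$, be a locally bounded family of holomorphic functions on $\Omega$. Suppose that for $k\in\Omega_0$, the maps $h\mapsto f_h(k)$ extend holomorphically, with a common bound, to a fixed neighborhood of $J$. Then $f_h(k)$ extends to a jointly holomorphic function near $\Omega\times J$.
\end{lemma}
\begin{proof}
By Montel's theorem and uniqueness, $f_h$ is continuous in $h$. Its Chebyshev coefficients $c_n(k)$ on $J$ are holomorphic and locally bounded on $\Omega$. They decay exponentially in $n$ on $\Omega_0$. By the two-constants theorem, they decay exponentially on every compact subset of $\Omega$. The Chebyshev series therefore converges near $\Omega\times J$.
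\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:an}]
(a) For $h$ in a small interval $J$ around $h_0$, put
\[\Pi_h(k):=\prod_{j\le5}\big(k_j^2-m(h)^2\big),\qquad u_h:=\Pi_h\hat\tau_5 .\]
We claim that if $I$ is not allowed, then $\Pi_h\hat\tau_{5,I}=0$ on a neighborhood of $p$ that does not depend on $h\in J$.

By the spectrum condition, $\hat\tau_{5,I}$ is supported in $\{k_I\in\overline V_+\}$. If $I$ or $I^c$ consists of one incoming and one outgoing index, then $p_I$ is spacelike, since the rapidities are distinct. If $I\subset\{1,2\}$ or $I\supset\{1,2\}$, then $p_I^0<0$. In the remaining cases, $I$ is a single outgoing index $j$, or $I^c$ is a single incoming index $j$. Then $\varphi(x_j)$ acts directly on the vacuum. By Theorem \ref{thm:mass}, the factor $k_j^2-m(h)^2$ annihilates this vector in a fixed neighborhood of the shell. This proves the claim.

By Lemma \ref{lem:EE}(a), Lemma \ref{lem:wedge} applies with $\hat v_I=\Pi_h(\hat\tau_5-\hat\tau_{5,I})$, uniformly in $h\in J$. So $u_h$ is the boundary value of a function $f_h$ on a fixed wedge $\mathcal W$, and the family $(f_h)$ is locally bounded.

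Let $q:=(p_j^0)_{j\le5}$. No $q_I$ vanishes, because $\theta>\vartheta>0$. In particular, $\hat\tau_5$ agrees with its truncated part near $p$. By Lemma \ref{lem:EE}(c), $u_h$ is also the boundary value of $\Pi_hH_5(\cdot\,;h)$ from $\mathscr T_q$. The convex sets $\mathcal W$ and $\mathscr T_q$ overlap in a wedge around the direction $e$. The two functions have the same boundary value there, so they coincide. Hence $f_h$ extends to the connected set
\[\Omega:=\mathcal W\cup\mathscr T_q,\]
and it is still locally bounded, uniformly in $h\in J$.

The tube contains a ball $\Omega_0$ of Euclidean points. At such a point, $H_5(k;h)$ is a limit of cumulants whose test functions are plane waves, the first multiplied by $\chi$ and the others by $\chi_L$, with $L\to\infty$. By \eqref{eq:cum} and Montel's theorem, it extends holomorphically in $h$ to a fixed disc, with a bound independent of $k$. By Theorem \ref{thm:mass}, $\Pi_h$ is holomorphic in $h$ as well. After shrinking $J$, Lemma \ref{lem:cross} shows that $f_h(k)$ is jointly holomorphic near $\Omega\times J$.

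Let $k(\zeta)$ be the point \eqref{eq:shell} with unit mass and complex rapidities $\zeta$. Take for $W$ a small, narrow wedge around the direction $d\Theta/d\vartheta$. The cone of $\mathcal W$ contains $\dot p$, so $m(h)k(\zeta)\in\mathcal W$ for $\zeta\in W$ and $h$ near $h_0$. Since $\dot p$ is tangent to the mass shell, the restriction of $u_h$ to the shell is the boundary value of $f_h(m(h)k(\zeta))$. Lemma \ref{lem:LSZ} gives
\begin{equation}\label{eq:Ah}
A_h(\zeta)=c(h)\,f_h\big(m(h)k(\zeta)\big),
\end{equation}
where $c(h)$ is non-zero and analytic by Theorem \ref{thm:mass}. This proves (a).

(b) Let $h_0=0$. By spin reversal, $f_h$ is odd in $h$, while $m(h)$ and $c(h)$ are even. Also $m(0)=1$. By \eqref{eq:Ah}, it suffices to show that $f':=\partial_hf_h|_{h=0}$ is a non-zero multiple of $\mathcal F$ on the shell.

By \eqref{eq:der} and Lemma \ref{lem:EE}(b), there is a constant $c'\ne0$ with
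\begin{equation}\label{eq:H6}
f'(k)=c'\,\Pi_0(k)H_6(k,0)
\end{equation}
on $\Omega_0$, where $H_6$ belongs to the zero-field theory. Both sides are holomorphic on $\mathscr T_q$, so \eqref{eq:H6} holds on all of it.

Next we apply Lemma \ref{lem:wedge} to $\Pi_0\hat\tau_6$ near $(p,0)$. The check made in (a) has two new cases.
\begin{itemize}
\item If $I$ or $I^c$ is $\{6\}$, then $\hat\tau_{6,I}$ vanishes near $(p,0)$, because $\varphi$ is centered and has a mass gap.
\item If $I$ or $I^c$ is $\{j,6\}$, the intermediate states have even fermion number by Lemma \ref{lem:free}. Their mass is $0$ or at least $2$, whereas $k_I^2$ is close to $1$. So $\hat\tau_{6,I}$ vanishes here too.
\end{itemize}
Thus $\Pi_0\hat\tau_6$ is the boundary value of a function $g$ on a wedge whose cone contains $(e,0)$ and $(\dot p,0)$.

Choose $q'$ near $(q,0)$ with $q'_6>0$. Since $\varphi$ is centered, $\hat\tau_6$ equals its truncated part near $(p,0)$. By Lemma \ref{lem:EE}(c), $g=\Pi_0H_6$ where this wedge meets $\mathscr T_{q'}$. Let $k_6\to0$ and use \eqref{eq:H6}. We get $f'(k)=c'g(k,0)$ for $k$ near $p$ with imaginary part near the direction $e$. By analytic continuation, the same holds near the direction $\dot p$.

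Finally, restrict $g$ to the shell \eqref{eq:shell}. All five rapidities are now free, and $k_6=-\sum_{j\le5}k_j$. By Lemmas \ref{lem:LSZ} and \ref{lem:free}, the boundary value of this restriction is a non-zero multiple of $\mathcal F$. As $\mathcal F$ is holomorphic near $\Theta(E)$, the restriction equals that multiple of $\mathcal F$ at complex rapidities too. Setting $k_6=0$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
A holomorphic function on a wedge vanishes identically if its boundary value vanishes on a non-empty open set. By Theorem \ref{thm:an}(a), for fixed $h$ the set $\{E\ge4:\Theta(E)\notin\operatorname{supp}A_h\}$ is therefore both open and closed in $[4,\infty)$. So it is enough to study
\[\mathcal E:=\{h:\ \Theta(4)\notin\operatorname{supp}A_h\}.\]
Near any $h_0$, this is the common zero set of the analytic functions $h\mapsto A_h(\zeta)$, $\zeta\in W$. Its set of accumulation points is thus open and closed in $\R$. Hence either $\mathcal E=\R$, or $\mathcal E$ has no accumulation point.

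The five rapidities of $\Theta(4)$ are distinct, so $\mathcal F\ne0$ near $\Theta(4)$. By Theorem \ref{thm:an}(b), small non-zero $h$ do not belong to $\mathcal E$. This excludes $\mathcal E=\R$.
\end{proof}

\section*{Appendix}
\textbf{Small complex fields.}
We prove Proposition \ref{prop:LY} for $h_0=0$ by an induction of Dobrushin's type on the FK representation. For analyticity at zero field on a fixed lattice see \cite{Ott20b}, and for the near-critical Lee--Yang gap see \cite{BCS26}.

Write $g(D):=a^{15/8}\sum_{x\in D}g(x)$. The Edwards--Sokal coupling gives
\[\Xi_\Lambda:=\langle e^{\Phi(g)}\rangle_{\Lambda,0}=\mathbb E^f_\Lambda\prod_{\text{clusters }D}\cosh g(D).\]
Tile the plane by squares of a large integer side $L$. We claim that if $\|g\|_\infty\le r$, with $r$ small, then for every finite $\Lambda$ and every square $B$,
\begin{equation}\label{eq:ind}
\Xi_\Lambda\ne0,\qquad|\Xi_\Lambda/\Xi_{\Lambda\setminus B}-1|\le\tfrac12 .
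\end{equation}

We argue by induction on $|\Lambda|$, and may assume that $B$ meets $\Lambda$. Couple $\omega\sim\mathbb P^f_\Lambda$ and $\omega'\sim\mathbb P^f_{\Lambda\setminus B}$ monotonically, exploring the $\omega$-clusters that meet $B$ edge by edge. Let $U$ be the union of these clusters. When the exploration ends, both configurations have conditional law $\mathbb P^f_{\Lambda\setminus U}$ outside $U$. Hence
\[\Xi_\Lambda-\Xi_{\Lambda\setminus B}=\mathbb E\big[(X-X')\,\Xi_{\Lambda\setminus U}\big],\]
where $X$ and $X'$ are the products of $\cosh g(D)$ over the clusters of $\omega$ and of $\omega'$ in $U$.

Let $\mathcal S$ be the set of squares that meet $U$. By the induction hypothesis, removing part of one square from a proper subset of $\Lambda$ changes $|\Xi|$ by a factor of at most $3$. So $|\Xi_{\Lambda\setminus U}/\Xi_{\Lambda\setminus B}|\le3^{|\mathcal S|}$.

The set $\mathcal S$ is connected and contains $B$. From each of its squares, apart from a bounded number near $B$, an open path travels distance $L$. Apply Lemma \ref{lem:FK} to a positive fraction of these squares, chosen far apart. For any $\varepsilon>0$ we get $\mathbb P(\mathcal S=S)\le C_\varepsilon\varepsilon^{|S|}$, once $L$ is large.

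On $\{\mathcal S=S\}$ we have $|X-1|\le V-1$, where $V:=\prod_D\cosh(ra^{15/8}|D\cap S|)$ and the product is over all clusters of $\omega$. Since $\cosh^2t\le\cosh2t$, the Gaussian inequality and Lemma \ref{lem:mix}(c) give
\[\mathbb E(V-1)^2\le\mathbb EV^2-1\le\langle e^{2r\Phi(1_S)}\rangle_{\Lambda,0}-1\le e^{Cr^2L^2|S|}-1.\]
The same bound holds for $X'$. By Cauchy--Schwarz,
\[|\Xi_\Lambda/\Xi_{\Lambda\setminus B}-1|\le2\sum_S3^{|S|}\big(C_\varepsilon\varepsilon^{|S|}\big)^{1/2}\big(e^{Cr^2L^2|S|}-1\big)^{1/2}.\]
There are at most $C^j$ sets $S$ of size $j$. Choose $\varepsilon$ small, then $L$ large, and then $r$ small. The sum is then at most $1/2$, which proves \eqref{eq:ind}.

By \eqref{eq:ind}, changing $g$ within one square changes $|\Xi_\Lambda|$ by a factor of at most $3$. For $\|g\|_\infty\le r/2$ and $f$ supported in one square, Cauchy's estimate gives $|\langle\Phi(f)\rangle_{\Lambda,g}|\le6\|f\|_\infty/r$. Summing over squares gives \eqref{eq:cum} for $n=1$, as required.\qed

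\end{document}
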